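\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\B{\mathbb{B}}
\newcommand\N{\mathbb{N}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Mscr{\mathscr{M}}
\newcommand\Pscr{\mathscr{P}}
\newcommand\ggot{\mathfrak{g}}
\newcommand\di{\partial}
\newcommand\Id{\mathrm{Id}}

\begin{document}

\begin{center}
{\bf\LARGE The Anders\'en--Lempert theorem\\[1mm] in complex contact geometry}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ \
We prove that the standard contact space $\C^{2n+1}$, and more generally the $1$-jet space of any holomorphically flexible Stein manifold, has the contact density property. Hence isotopies of contact embeddings of holomorphically convex sets can be approximated by global contactomorphisms. It follows that the $1$-jet space of every open Riemann surface is contactomorphic to a Runge domain in $\C^3$, that there are contact Fatou--Bieberbach domains avoiding any polynomially convex compact set, and that the ball of $\C^{2n+1}$ is foliated by complete closed Legendrian submanifolds.

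\smallskip
\noindent{\bf Keywords}\ \ Complex contact manifold, density property, holomorphic Legendrian curve, Runge domain, complete submanifold.

\smallskip
\noindent{\bf MSC (2020)}\ \ 53D10, 32M17, 32E30, 32H02, 32Q56}
\end{quote}

\section{Introduction and main results}\label{sec:intro}

Let $n\in\N=\{1,2,\ldots\}$. In this paper, a {\em complex contact manifold} is a connected complex manifold $W$ of dimension $2n+1$ together with a holomorphic $1$-form $\eta$ such that $\eta\wedge(d\eta)^n$ has no zeros. Its {\em contact structure} is the subbundle $\ker\eta\subset TW$. An immersion into $W$ is {\em Legendrian} if it is tangent to $\ker\eta$. A {\em contact embedding} is an injective holomorphic map between contact manifolds of the same dimension which preserves the contact structures, so it may multiply the contact form by a nowhere vanishing function. A bijective one is a {\em contactomorphism}. A holomorphic vector field is a {\em contact field} if its local flow preserves $\ker\eta$, and it is {\em complete} if the flow exists for all complex times.

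The basic example is $\C^{2n+1}$ with the form
\[
	\eta_0=dz+\sum_{j=1}^n x_j\,dy_j.
\]
It is the case $Y=\C^n$ of the {\em $1$-jet space} $J^1Y=T^*Y\times\C$ of a connected complex manifold $Y$. The contact form of $J^1Y$ is given by the same formula, where $y$ are local coordinates on $Y$, $x$ are the dual coordinates on the fibres of $T^*Y$, and $z\in\C$.

A central problem in the subject is to understand which Legendrian submanifolds a given contact manifold contains, and how they sit in it. Alarc\'on, Forstneri\v c, and L\'opez \cite{AFL} embedded every open Riemann surface as a proper Legendrian curve in $\C^3$, and Alarc\'on \cite{A1} did so in $SL_2(\C)$. Forstneri\v c \cite{F3} found, on the other hand, contact structures on $\C^{2n+1}$ without nonconstant entire Legendrian curves.

The constructions in \cite{AFL,A1} deform the curve and leave the ambient space alone. For ordinary holomorphic embeddings there is a second method, the Anders\'en--Lempert theory, which moves the ambient space by automorphisms. It was established for volume preserving maps by Anders\'en \cite{An}, for general holomorphic maps by Anders\'en and Lempert \cite{AL} and by Forstneri\v c and Rosay \cite{FR}, and for symplectic maps by Forstneri\v c \cite{F1}; see \cite{FK} for a survey. These are three of Cartan's four simple infinite pseudogroups. To our knowledge the fourth case, that of contact transformations, has remained open. The purpose of this paper is to settle it.

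Following Varolin \cite{V}, we say that $W$ has the {\em contact density property} if the Lie algebra generated by its complete contact fields is dense, for the compact-open topology, in the Lie algebra of all its contact fields. A complex manifold is {\em holomorphically flexible} if complete holomorphic vector fields span each of its tangent spaces. Complex Lie groups and their homogeneous spaces are examples.

\begin{theorem}\label{th:density}
If $Y$ is a holomorphically flexible Stein manifold, then $J^1Y$ has the contact density property. In particular, $(\C^{2n+1},\eta_0)$ has it for every $n\in\N$.
\end{theorem}

No density property of $Y$ is assumed, and $Y$ may be a curve. Some flexibility of $Y$ is necessary (see Remark \ref{rem:converse}). The proof is short, and it relies on the contact fields which do {\em not} preserve the form. Taking brackets with them amounts, up to terms that can be cancelled, to multiplication by functions on $Y$. This produces a large $\Oscr(Y)$-module inside the Lie algebra generated by complete fields. The idea of looking for such a module is due to Kaliman and Kutzschebauch \cite{KK}.

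The density property yields the following approximation theorem. In contrast with the volume preserving and symplectic cases, it requires no cohomological assumption.

\begin{theorem}\label{th:AL}
Let $W$ be a Stein contact manifold with the contact density property, and let $U\subset W$ be an open neighborhood of a compact set $K$. Let $\varphi_t\colon U\to W$, $t\in[0,1]$, be a piecewise smooth isotopy of contact embeddings such that $\varphi_0=\Id$ and $\varphi_t(K)$ is $\Oscr(W)$-convex for all $t$. Then $\varphi_1$ is a uniform limit, on some neighborhood of $K$, of contactomorphisms of $W$.
\end{theorem}

In particular, every contact embedding of the unit ball $\B\subset\C^{2n+1}$ onto a Runge domain is a locally uniform limit of contactomorphisms (Corollary \ref{co:ball}). Recall that a domain $\Omega\subset W$ is {\em Runge} if $\Oscr(W)$ is dense in $\Oscr(\Omega)$.

We give three applications. A thin neighborhood of a noncompact Legendrian curve has a standard form, as shown by Alarc\'on and Forstneri\v c \cite{AF}. The first application says that, in manifolds with the contact density property, the whole model space fits.

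\begin{theorem}\label{th:tubes}
Let $W$ be a Stein contact manifold of dimension $2n+1$ with the contact density property, and let $F\colon X\to W$ be a proper holomorphic Legendrian embedding of a connected $n$-dimensional manifold. Then there are contact embeddings of $J^1X$ onto Runge domains in $W$ whose restrictions to the zero section approximate $F$ uniformly on compact sets.
\end{theorem}

Together with \cite[Theorem 1.1]{AFL}, this gives the following.

\begin{corollary}\label{co:RS}
Let $M$ be any open Riemann surface and $\theta$ be a holomorphic $1$-form without zeros on $M$. Then $(M\times\C^2,\,dz+x\theta)$ is contactomorphic to a Runge domain in $(\C^3,\eta_0)$.
\end{corollary}

Corollary \ref{co:RS} is close to the problem, recalled in \cite{A1}, of embedding open Riemann surfaces in $\C^2$. Suppose that an embedding as in the corollary preserved the contact {\em forms}. It would then commute with translations in $z$, and so it would induce an injective holomorphic map $M\times\C\to\C^2$. Our method does not preserve the forms, and it leaves that problem open.

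The structures in \cite{F3} are restrictions of $\ker\eta_0$ to Fatou--Bieberbach domains. The second application provides such domains on which the restricted structure is again the standard one.

\begin{theorem}\label{th:FB}
Let $W$ be as in Theorem \ref{th:tubes}, let $L\subset W$ be a compact $\Oscr(W)$-convex set, and let $p\in W\setminus L$. There is a Runge domain $\Omega$, with $p\in\Omega\subset W\setminus L$, which is contactomorphic to $(\C^{2n+1},\eta_0)$.
\end{theorem}

The third application concerns Yang's problem on bounded complex submanifolds which are {\em complete}, meaning that every divergent path in them has infinite length. Individual complete bounded Legendrian curves were constructed in \cite{MUY,AFL}.

\begin{theorem}\label{th:foliation}
For every $n\in\N$ there is a holomorphic submersion $\B\to\C^{n+1}$ on the unit ball of $\C^{2n+1}$ all of whose nonempty fibres are complete Legendrian submanifolds.
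\end{theorem}

The map $\mathfrak Y\colon\C^3\to SL_2(\C)$ used in \cite{MUY,A1}, with rows $(e^{-z},xe^z)$ and $(ye^{-z},(1+xy)e^z)$, is a contact embedding on a neighborhood of $\overline\B$. Hence the bounded domain $\mathfrak Y(\B)\subset SL_2(\C)$ is foliated by complete Legendrian curves, and each leaf projects to a bounded, weakly complete flat front in $\mathbb H^3$. We do not know whether $SL_2(\C)$ itself has the contact density property.

The proofs of the applications adapt known constructions to the contact setting. For Theorems \ref{th:tubes} and \ref{th:FB} the model is the construction of Runge tubes by Forstneri\v c and Wold \cite{FW}. For Theorem \ref{th:foliation} it is Alarc\'on's construction of complete foliations \cite{A2}, which builds on \cite{G,AGL}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects notation and standard facts. Theorem \ref{th:density} is proved in Section \ref{sec:density}, and Theorem \ref{th:AL} in Section \ref{sec:AL}. The applications occupy Sections \ref{sec:tubes} and \ref{sec:foliation}.

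\section{Preliminaries}\label{sec:prelim}

We write $\Oscr(W)$ for the algebra of holomorphic functions on $W$, with the compact-open topology. A property holds {\em near} a set if it holds on some open neighborhood of that set.

\subsection{Holomorphic convexity}
Let $W$ be a Stein manifold. We shall use the following standard facts; see \cite{F2,St}.
\begin{enumerate}[\rm (H1)]
\item A compact $\Oscr(W)$-convex set has a basis of compact $\Oscr(W)$-convex neighborhoods. It remains $\Oscr(W)$-convex when a point is added to it.
\item Let $K\subset L$ be compact sets, with $L$ being $\Oscr(W)$-convex. Assume that for each $q\in L\setminus K$ there is a function $f$, holomorphic near $L$, with $|f(q)|>\max_K|f|$. Then $K$ is $\Oscr(W)$-convex, by the Oka--Weil theorem.
\item The union of two disjoint compact convex sets in a Euclidean space is polynomially convex.
\item Let $E\to W$ be a holomorphic vector bundle. An $\Oscr(W)$-module of holomorphic sections of $E$ whose values span every fibre is dense in the space of all holomorphic sections.
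\end{enumerate}
To see (H4), note that finitely many sections in the module span $E$ near a given $\Oscr(W)$-convex compact set. By Cartan's Theorem B, any section is there a combination of them with holomorphic coefficients, and the Oka--Weil theorem applies to the coefficients.

\subsection{Contact Hamiltonians}
The map $V\mapsto\eta(V)$ is an isomorphism from the contact fields on an open subset of $(W,\eta)$ onto the holomorphic functions on that subset; see \cite[Appendix A]{AFL}. Its inverse $h\mapsto V_h$ is a differential operator of first order, and $h$ is called the {\em Hamiltonian} of $V_h$. In coordinates in which $\eta=\eta_0$,
\begin{equation}\label{eq:Vh}
	V_h=(h-\mathcal Eh)\,\di_z+\sum_{j=1}^n\big((x_jh_z-h_{y_j})\,\di_{x_j}+h_{x_j}\di_{y_j}\big),
	\qquad \mathcal E=\sum_{j=1}^n x_j\di_{x_j}.
\end{equation}
The Lie derivative of $\eta_0$ along $V_h$ is $h_z\eta_0$. Hence $[V_f,V_g]=V_{\{f,g\}}$, where $\{f,g\}=V_f(g)-f_zg$. Explicitly,
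\begin{equation}\label{eq:bracket}
	\{f,g\}=\sum_{j=1}^n\big(f_{x_j}g_{y_j}-f_{y_j}g_{x_j}\big)+(f-\mathcal Ef)\,g_z-(g-\mathcal Eg)\,f_z.
\end{equation}
On functions independent of $z$ this is the Poisson bracket.

For $t>0$ and $q=(x^0,y^0,z^0)$, the affine maps
\begin{equation}\label{eq:affine}
	\delta_t(x,y,z)=(tx,ty,t^2z),\qquad
	\tau_q(x,y,z)=\Big(x+x^0,\;y+y^0,\;z+z^0-\sum_j x_j^0y_j\Big)
\end{equation}
are contactomorphisms of $\C^{2n+1}$, and $\tau_q(0)=q$.

\subsection{Neighborhoods of Legendrian submanifolds}
We identify $X$ with the zero section of the vector bundle $J^1X\to X$. The following lemma is the holomorphic version of a classical one; cf.\ \cite{AF} for curves.

\begin{lemma}\label{lem:nbhd}
Let $(W,\eta)$ be a Stein contact manifold of dimension $2n+1$ and $F\colon X\to W$ be a proper Legendrian embedding with $\dim X=n$. Then $F$ extends to a local biholomorphism from a neighborhood of $X$ in $J^1X$ to $W$ which preserves the contact structures.
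\end{lemma}

\begin{proof}
The bundle $TX$ is Lagrangian in the symplectic bundle $(F^*\ker\eta,d\eta)$. Its Lagrangian complements form an affine bundle over the Stein manifold $X$, so there is a holomorphic one, and $d\eta$ identifies it with $T^*X$. Adding the Reeb field of $\eta$, we get an isomorphism $I\colon TX\oplus T^*X\oplus\C\to F^*TW$. It pulls $\eta$ and $d\eta$ back to the values of $\eta_0$ and $d\eta_0$ at the points of $X$.

The Docquier--Grauert theorem gives a holomorphic extension $H$ of $F$ to a neighborhood of $X$ with $dH=I$ along $X$. The forms $\beta_t=(1-t)\eta_0+tH^*\eta$, $t\in[0,1]$, satisfy $\beta_t=\eta_0$ and $d\beta_t=d\eta_0$ at the points of $X$, so they are contact forms near $X$. Let $U_t$ be the holomorphic vector field tangent to $\ker\beta_t$ for which $\dot\beta_t+\iota_{U_t}d\beta_t$ vanishes on $\ker\beta_t$. It is zero on $X$. So its flow $g_t$ is defined near $X$ for $t\in[0,1]$, fixes $X$ pointwise, and carries $\ker\eta_0$ to $\ker\beta_t$. The map $H\circ g_1$ is the required extension.
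\end{proof}

\section{Proof of Theorem \ref{th:density}}\label{sec:density}

Let $Y$ be a holomorphically flexible Stein manifold of dimension $n$. Denote by $\Pscr_d$ the space of holomorphic functions on $T^*Y$ which are homogeneous polynomials of degree $d$ on each fibre. These are the sections of the $d$-th symmetric power of $TY$. Set $\Pscr=\bigoplus_{d\ge0}\Pscr_d$. We have $\Pscr_0=\Oscr(Y)$, and each vector field $V=\sum_j V^j\di_{y_j}$ on $Y$ defines the function $h_V=\sum_j x_jV^j\in\Pscr_1$. Taylor expansion along the fibres of $J^1Y\to Y$ shows that $\Pscr[z]$ is dense in $\Oscr(J^1Y)$.

We shall deduce Theorem \ref{th:density} from the following more precise statement.

\begin{theorem}\label{th:generators}
Let $\ggot$ be the smallest closed complex Lie subalgebra of $(\Oscr(J^1Y),\{\cdot,\cdot\})$ which contains
\begin{enumerate}[\rm (i)]
\item the functions $a+bz$ with $a,b\in\Oscr(Y)$, and
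\item the functions $h_V^k$, where $k\in\N$ and $V$ is a complete holomorphic vector field on $Y$.
\end{enumerate}
Then $\ggot=\Oscr(J^1Y)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:density} assuming Theorem \ref{th:generators}]
It suffices to check that the functions in (i) and (ii) are Hamiltonians of complete fields. By \eqref{eq:Vh}, the flow of $V_{a+bz}$ is given by
\[
	\dot y=0,\qquad \dot z=a+bz,\qquad \dot x_j=bx_j-a_{y_j}-zb_{y_j}.
\]
On each fibre of $J^1Y\to Y$ this is an affine system with constant coefficients, so it is complete.

Let $h=h_V$ be as in (ii). The field $V_h$ is the cotangent lift of $V$. It is complete, and $h$ is constant on its orbits. Hence $V_{h^k}=kh^{k-1}V_h+(1-k)h^k\di_z$ is complete too.
\end{proof}

For $a\in\Oscr(Y)$ consider the operator
\[
	D_a=-\sum_{j=1}^n a_{y_j}\di_{x_j}\colon\Pscr_d\to\Pscr_{d-1}.
\]
These operators are $\Oscr(Y)$-linear derivations, they commute, and $D_{ab}=aD_b+bD_a$. For $g\in\Pscr[z]$, $p\in\Pscr_d$, and $k\ge0$, formula \eqref{eq:bracket} gives
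\begin{align}
	\{a,g\}&=D_ag+ag_z,\label{eq:a}\\
	\{az,z^kp\}&=z^{k+1}D_ap+(k+d-1)\,z^kap.\label{eq:az}
\end{align}
Set
\[
	\Mscr=\{p\in\Pscr\colon ap\in\ggot\ \text{for all } a\in\Oscr(Y)\}.
\]
This is an $\Oscr(Y)$-module, it is contained in $\ggot$, and it contains $\Pscr_0$. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:module}
Let $b\in\Oscr(Y)$.
\begin{enumerate}[\rm (a)]
\item If $p\in\ggot\cap\Pscr_d$ and $d\ne2$, then $D_bp\in\Mscr$.
\item If $p,q\in\Mscr$, then $D_b(pq)\in\Mscr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in\Oscr(Y)$, and let $p$ be as in (a). By \eqref{eq:az} with $k=0$, followed by \eqref{eq:a},
\[
	\{b,\{az,p\}\}=zD_bD_ap+bD_ap+(d-1)\,aD_bp.
\]
The term containing $z$ is symmetric in $a$ and $b$. Therefore
\[
	\{b,\{az,p\}\}-\{a,\{bz,p\}\}=(d-2)(aD_bp-bD_ap)\in\ggot.
\]
We also have $\{ab,p\}=aD_bp+bD_ap\in\ggot$. Since $d\neq2$, it follows that $aD_bp\in\ggot$. This proves (a).

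Now let $p,q\in\Mscr$. The functions $bp$, $aq$, $p$, and $abq$ lie in $\ggot$ and do not depend on $z$. The Leibniz rule for the Poisson bracket gives
\[
	\{bp,aq\}-\{p,abq\}=p\,\{b,aq\}-aq\,\{p,b\}=a\,(pD_bq+qD_bp)=aD_b(pq).
\]
This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generators}]
{\em Step 1: $\Pscr\subset\ggot$.}
Fix $y^0\in Y$. Choose complete fields $V_1,\ldots,V_n$ on $Y$ which form a basis at $y^0$, and functions $y_1,\ldots,y_n\in\Oscr(Y)$ whose differentials at $y^0$ form the dual basis. Use the $y_j$ as local coordinates. On the fibre $T^*_{y^0}Y$ we then have
\[
	h_{V_j}=x_j,\qquad D_{y_j}=-\di_{x_j}.
\]
Call a monomial in $x_1,\ldots,x_n$ of degree $d$ {\em attained} if it is the restriction to this fibre of an element of $\Mscr\cap\Pscr_d$.

The monomial $1$ is attained. For $k\ge2$ the monomial $x_j^k$ is attained, by Lemma \ref{lem:module}(a) with $p=h_{V_j}^{k+1}$ and $b=y_j$. Assume that a monomial $m$ in $x_1,\ldots,x_{j-1}$ is attained, and let $k\ge1$. Since $x_j^{k+1}$ is attained and
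\[
	\di_{x_j}\big(x_j^{k+1}m\big)=(k+1)\,x_j^km,
\]
Lemma \ref{lem:module}(b) shows that $x_j^km$ is attained. By induction on $j$, every monomial is attained.

As $y^0$ was arbitrary, (H4) shows that $\Mscr\cap\Pscr_d$ is dense in $\Pscr_d$ for every $d$. Since $\ggot$ is closed, $\Pscr\subset\ggot$.

\smallskip
\noindent{\em Step 2: $z^k\Pscr\subset\ggot$ for all $k\ge0$.}
The case $k=0$ is Step 1. Assume the claim for some $k$, and let $d\ge0$. By \eqref{eq:az} we have $z^{k+1}D_ap\in\ggot$ for all $a\in\Oscr(Y)$ and $p\in\Pscr_{d+1}$. The linear span of these functions $D_ap$ is an $\Oscr(Y)$-submodule of $\Pscr_d$. Its values span every fibre, because each homogeneous polynomial is a partial derivative of another one. By (H4) it is dense in $\Pscr_d$, so $z^{k+1}\Pscr_d\subset\ggot$.

Thus the closed space $\ggot$ contains the dense subspace $\Pscr[z]$, and the proof is complete.
\end{proof}

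\begin{remark}\label{rem:converse}
If $Y$ is Stein and $J^1Y$ has the contact density property, then $Y$ is an Oka manifold. Indeed, the closed linear span of the complete contact fields is invariant under their flows, so it is a Lie algebra. It therefore contains all contact fields, and these span every tangent space by \eqref{eq:Vh}. So $J^1Y$ is a holomorphically flexible Stein manifold, hence Oka, and the same holds for its retract $Y$; see \cite[Chapter 5]{F2}. In particular, if $M$ is an open Riemann surface, then $J^1M$ has the contact density property if and only if $M$ is $\C$ or $\C\setminus\{0\}$.
\end{remark}

\section{Proof of Theorem \ref{th:AL}}\label{sec:AL}

We follow the scheme of \cite{FR}, but we approximate Hamiltonians instead of vector fields. We use a standard consequence of the product formulas for flows (see \cite[\S4.8]{F2}):

\begin{enumerate}[\rm (T)]
\item Let $V$ belong to the Lie algebra generated by a family of complete holomorphic vector fields. Assume that the flow of $V$ exists on a compact set for all times in $[0,t]$. Then its time-$t$ map is a uniform limit, on that set, of finite compositions of flows of fields in the family.
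\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:AL}]
It is enough to treat a smooth isotopy. The vector field $\dot\varphi_t\circ\varphi_t^{-1}$ is a contact field on $\varphi_t(U)$. Let $h_t$ be its Hamiltonian.

By (H1) and the compactness of $[0,1]$, there are a partition of $[0,1]$ into closed intervals $I_i$, compact $\Oscr(W)$-convex sets $L_i$, and a compact neighborhood $K'\subset U$ of $K$, such that
\[
	\varphi_t(K')\subset\mathring L_i\subset L_i\subset\varphi_t(U)\quad\text{for all } t\in I_i.
\]
Subdivide each $I_i$ into short intervals, and on each of them replace $h_t$ by its value at the initial point. By the Oka--Weil theorem, this value can be approximated uniformly on $L_i$ by a function $h\in\Oscr(W)$. The Cauchy estimates then show that $V_h$ approximates the corresponding contact field on compact subsets of $\mathring L_i$. By the contact density property, $V_h$ can in turn be approximated on $L_i$ by a field in the Lie algebra generated by complete contact fields.

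We obtain a time-dependent field $\widetilde V_t$, piecewise constant in $t$, with values in that Lie algebra. It is as close as we wish to $\dot\varphi_t\circ\varphi_t^{-1}$ on a fixed neighborhood of $\varphi_t(K')$, uniformly in $t$. By Gronwall's inequality, its flow exists on $K'$ up to time $1$ and is as close as we wish to $\varphi_t$ there.

Finally, apply (T) on each interval where $\widetilde V_t$ is constant. The time-one map is then approximated near $K$ by compositions of flows of complete contact fields, and these are contactomorphisms of $W$.
\end{proof}

\begin{corollary}\label{co:ball}
Every contact embedding $F\colon\B\to\C^{2n+1}$ with Runge image is a locally uniform limit of contactomorphisms of $\C^{2n+1}$.
\end{corollary}

\begin{proof}
Composing with a map $\tau_q^{-1}$ from \eqref{eq:affine}, we may assume that $F(0)=0$. Since $dF_0$ preserves the hyperplane $\{z=0\}$, the last component of $F$ has no linear terms in $x$ or $y$. Hence the contact embeddings $F_t=\delta_t^{-1}\circ F\circ\delta_t$ of $\B$, $0<t\le1$, extend smoothly to $t=0$. The limit has the form
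\[
	F_0(x,y,z)=\big(A(x,y),\,cz+Q(x,y)\big),
\]
where $A$ is linear and invertible, $c\ne0$, and $Q$ is quadratic. So $F_0$ is a contactomorphism of $\C^{2n+1}$.

Let $K\subset\B$ be a closed ball centered at $0$. Since $F(\B)$ is a Stein Runge domain and $\delta_t(K)$ is convex, the set $F_t(K)$ is polynomially convex for every $t$. Theorems \ref{th:density} and \ref{th:AL}, applied to the isotopy $F_0^{-1}\circ F_t$, conclude the proof.
\end{proof}

\section{Proof of Theorems \ref{th:tubes} and \ref{th:FB}}\label{sec:tubes}

Throughout this section, $W$ is a Stein contact manifold with the contact density property, and $Z$ is a Stein contact manifold of the same dimension. Let $\sigma_t$, $0<t\le1$, be a smooth family of contactomorphisms of $Z$ with $\sigma_1=\Id$. Both theorems follow from a recursive use of the next lemma.

\begin{lemma}\label{lem:step}
Let $K\subset Z$ be a compact $\Oscr(Z)$-convex set with $\sigma_t(K)\subset K$ for all $t$. Let $G$ be a contact embedding of a neighborhood of $K$ into $W$. Let $L\subset W\setminus G(K)$ be a compact set, possibly empty, such that $G(K)\cup L$ is $\Oscr(W)$-convex. Then for each $s\in(0,1)$ there are contactomorphisms $\Psi$ of $W$ for which
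\begin{enumerate}[\rm (i)]
\item $\Psi\circ G\circ\sigma_s$ is arbitrarily close to $G$ on $K$, and
\item $\Psi$ is arbitrarily close to the identity on a fixed neighborhood of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\in[s,1]$ define $\varphi_t=G\circ\sigma_t\circ G^{-1}$ near $G(K)$ and $\varphi_t=\Id$ near $L$. On a small neighborhood of $G(K)\cup L$ this is an isotopy of contact embeddings, and $\varphi_1=\Id$.

The set $\sigma_t(K)\subset K$ is $\Oscr(Z)$-convex. For $f\in\Oscr(Z)$, the function equal to $f\circ G^{-1}$ near $G(K)$ and to $0$ near $L$ is holomorphic. Using these functions in (H2), we see that $G(\sigma_t(K))\cup L$ is $\Oscr(W)$-convex.

By Theorem \ref{th:AL}, there are contactomorphisms of $W$ converging to $\varphi_s$ near $G(K)\cup L$. Their inverses converge to $\varphi_s^{-1}$ near $G(\sigma_s(K))\cup L$, and so they satisfy (i) and (ii).
\end{proof}

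\begin{lemma}\label{lem:limit}
Let $K_1\Subset K_2\Subset\cdots$ be compact sets exhausting $Z$, with $\mathring K_1\neq\emptyset$. For each $j$, let $G_j$ be a contact embedding of a neighborhood of $K_j$ into $W$ such that $G_j(K_j)$ is $\Oscr(W)$-convex. If $G_{j+1}$ is close enough to $G_j$ on $K_j$ for every $j$, then $G=\lim G_j$ is a contact embedding of $Z$ onto a Runge domain. Moreover, $G(Z)$ is disjoint from any set which is disjoint from all the sets $G_j(K_j)$.
\end{lemma}

\begin{proof}
If the approximations are close enough, the limit exists and has maximal rank at some point of $\mathring K_1$. A nondegenerate limit of injective equidimensional holomorphic maps on a connected manifold is injective, by Hurwitz's theorem. Clearly $G$ preserves the contact structures. By Rouch\'e's theorem, for each $i$ we have
\begin{equation}\label{eq:Rouche}
	G(K_i)\subset G_j(K_{i+1})\quad\text{for all large $j$},
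\end{equation}
and this gives the last assertion.

Let $f\in\Oscr(G(Z))$. The function $f\circ G\circ G_j^{-1}$ is holomorphic near $G_j(K_j)$, so by the Oka--Weil theorem it is a uniform limit on that set of functions in $\Oscr(W)$. In view of \eqref{eq:Rouche}, it tends to $f$ uniformly on $G(K_i)$ as $j\to\infty$. Hence $G(Z)$ is Runge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tubes}]
Take $Z=J^1X$ and $\sigma_t(x,y,z)=(tx,y,tz)$, so that $\sigma_t^*\eta_0=t\eta_0$. Exhaust $X$ by compact $\Oscr(X)$-convex sets $A_1\Subset A_2\Subset\cdots$, where $A_1$ has interior points and contains the set on which $F$ is to be approximated. Realize $Z$ as a holomorphic subbundle of some $X\times\C^m$, and set
\[
	K_j=\{(y,w)\in Z\subset X\times\C^m\colon y\in A_j,\ |w|\le j\}.
\]
These sets are $\Oscr(Z)$-convex, they exhaust $Z$, and $\sigma_t(K_j)\subset K_j$.

Let $H$ be the extension of $F$ given by Lemma \ref{lem:nbhd}. It is injective on some neighborhood $U_j$ of $A_j$ in $Z$. Since $F$ is a proper embedding, $F(A_j)$ is $\Oscr(W)$-convex. By (H1) it has a compact $\Oscr(W)$-convex neighborhood $N_j\subset H(U_j)$. Choose $1>t_1>t_2>\cdots>0$ so that
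\[
	\sigma_{t_j}(K_j)\subset U_j\quad\text{and}\quad H(\sigma_{t_j}(K_j))\subset N_j.
\]
By (H2), the set $H(\sigma_{t_j}(K_j))$ is $\Oscr(W)$-convex. Hence, for any contactomorphism $\Phi_j$ of $W$, the map
\[
	G_j=\Phi_j\circ H\circ\sigma_{t_j}
\]
is a contact embedding near $K_j$ and $G_j(K_j)$ is $\Oscr(W)$-convex.

Set $\Phi_1=\Id$, so that $G_1=F$ on $A_1$. Given $\Phi_j$, apply Lemma \ref{lem:step} to $G_j$ and $K_j$, with $L=\emptyset$ and $s=t_{j+1}/t_j$, and set $\Phi_{j+1}=\Psi\circ\Phi_j$. Then $G_{j+1}=\Psi\circ G_j\circ\sigma_s$ is as close as we wish to $G_j$ on $K_j$. Lemma \ref{lem:limit} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:RS}]
The form $\theta$ identifies $J^1M$ with $(M\times\C^2,dz+x\theta)$. By \cite[Theorem 1.1]{AFL} there is a proper Legendrian embedding $M\to\C^3$. Now apply Theorems \ref{th:density} and \ref{th:tubes}.
\end{proof}

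\begin{proof}[Proof of Theorem \ref{th:FB}]
Take $Z=\C^{2n+1}$, $\sigma_t=\delta_t$, and $K_j=j\overline\B$. Darboux's theorem \cite[Appendix A]{AFL} gives a contact embedding $H$ of a neighborhood of $0\in Z$ into $W$ with $H(0)=p$. By (H1), the set $L\cup\{p\}$ has an $\Oscr(W)$-convex neighborhood which is a disjoint union of two compact sets $L_1$ and $N$. Here $L\subset\mathring L_1$, $p\in\mathring N$, and $N$ lies in the image of $H$. Set $G_1=H\circ\delta_t$, with $t>0$ so small that $G_1(K_1)\subset N$. In view of (H2), the following conditions hold for $j=1$:
\begin{enumerate}[\rm (a$_j$)]
\item $G_j$ is a contact embedding near $K_j$, and $L_j$ is a compact set with $L\subset\mathring L_j$.
\item $G_j(K_j)\cap L_j=\emptyset$, and $G_j(K_j)\cup L_j$ is $\Oscr(W)$-convex.
\end{enumerate}

Assume that they hold for some $j$. Choose $s$ with $\delta_s(K_{j+1})\subset K_j$, and let $\Psi$ be given by Lemma \ref{lem:step} for $G_j$, $K_j$, and $L_j$. Set
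\[
	G_{j+1}=\Psi\circ G_j\circ\delta_s,\qquad L_{j+1}=\Psi(L_j).
\]
Condition (a$_{j+1}$) holds if $\Psi$ is close enough to the identity near $L_j$. Condition (b$_{j+1}$) follows from (b$_j$) and (H2). Furthermore, $G_{j+1}$ is as close as we wish to $G_j$ on $K_j$.

Each $G_j(K_j)$ is $\Oscr(W)$-convex by (b$_j$) and (H2), and it is disjoint from $L$. By Lemma \ref{lem:limit}, the limit map $G$ is a contact embedding of $\C^{2n+1}$ onto a Runge domain in $W$ which avoids $L$. This domain contains $p=G_1(0)$ provided that $G$ is close enough to $G_1$ on $K_1$.
\end{proof}

\section{Proof of Theorem \ref{th:foliation}}\label{sec:foliation}

A contact isotopy need not be able to shrink a convex set within a small neighborhood of itself. We therefore first move the set away, and shrink it only afterwards.

\begin{lemma}\label{lem:move}
Let $K,T\subset\C^{2n+1}$ be disjoint compact convex sets and $O\subset\C^{2n+1}$ be an unbounded open set. There are contactomorphisms of $\C^{2n+1}$, arbitrarily close to the identity on $K$, which map $T$ into $O$.
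\end{lemma}

\begin{proof}
Choose a nonconstant complex affine function $\ell$ with $\Re\ell<0$ on $K$ and $\Re\ell>0$ on $T$. There is an affine function $h$ of $(x,y)$ with $V_h(\ell)\equiv1$. Indeed, if $\ell_z\ne0$ take $h=1/\ell_z$. Otherwise \eqref{eq:Vh} gives
\[
	V_h(\ell)=\sum_j\big(h_{x_j}\ell_{y_j}-h_{y_j}\ell_{x_j}\big),
\]
and a suitable linear $h$ works. The flow $\psi_r$ of $V_h$ consists of affine contactomorphisms, and $\ell\circ\psi_r=\ell+r$. Choose $R>0$ so large that $\Re\ell>0$ on $\psi_R(\delta_t(T))$ for all $t\in[0,1]$. Choose also a smooth path $\gamma\colon[0,1]\to\C^{2n+1}\setminus K$ from $\psi_R(0)$ to a point of $O$.

For $\epsilon>0$, concatenate the following three isotopies of affine contactomorphisms:
\begin{enumerate}[\rm (1)]
\item $\psi_r$, as $r$ goes from $0$ to $R$.
\item $\psi_R\circ\delta_t$, as $t$ goes from $1$ to $\epsilon$.
\item $\tau_{\gamma(u)}\circ\tau_{\gamma(0)}^{-1}\circ\psi_R\circ\delta_\epsilon$, as $u$ goes from $0$ to $1$.
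\end{enumerate}
The image of $T$ is convex at all times. During (1) and (2) it lies in $\{\Re\ell>0\}$. If $\epsilon$ is small, then during (3) it stays close to $\gamma(u)$, so it avoids $K$ and ends inside $O$.

Use this isotopy near $T$ and the identity near $K$. By (H3), the image of $K\cup T$ is polynomially convex at all times. Theorems \ref{th:density} and \ref{th:AL} conclude the proof.
\end{proof}

We use the labyrinths of Alarc\'on, Globevnik, and L\'opez \cite{AGL}. A {\em tangent ball} is a closed round ball in a real affine hyperplane which is tangent, at the center $c\neq0$ of the ball, to the sphere $|c|\,b\B$. It is shown in \cite{AGL} that there is a sequence of pairwise disjoint tangent balls $T_i\subset\B$, with centers $c_i$, having the following properties:
\begin{enumerate}[\rm (L1)]
\item $|c_1|\le|c_2|\le\cdots$ and $|c_i|\to1$.
\item If $|c_k|=|c_i|$, then $T_k$ and $T_i$ have the same radius. If $|c_k|<|c_i|$, then $T_k\subset|c_i|\B$.
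\item Every divergent path in $\B$ which meets only finitely many of the sets $T_i$ has infinite length.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:foliation}]
Choose numbers $0<\rho_i<|c_i|$ increasing to $1$. Let $K_i$ be the convex hull of $\rho_i\overline\B\cup T_1\cup\cdots\cup T_{i-1}$. We claim that $K_i\cap T_i=\emptyset$.

Let $\Pi$ be the real hyperplane containing $T_i$, and let $\Pi^-$ be the open half-space bounded by $\Pi$ which contains $0$. The ball $|c_i|\B$ lies in $\Pi^-$. It contains $\rho_i\overline\B$ and every $T_k$ with $|c_k|<|c_i|$. Now let $k<i$ and $|c_k|=|c_i|$. By (L2), $T_k$ lies in the closed ball centered at $0$ whose intersection with $\Pi$ is $T_i$. Since $T_k\cap T_i=\emptyset$, the connected set $T_k$ misses $\Pi$. As $c_k\in\Pi^-$, we get $T_k\subset\Pi^-$. Hence $K_i\subset\Pi^-$, which proves the claim.

We now construct contactomorphisms $\Phi_0=\Id,\Phi_1,\Phi_2,\ldots$ of $\C^{2n+1}$. Fix $\epsilon\in(0,1)$. Given $\Phi_{i-1}$, apply Lemma \ref{lem:move} to $K_i$, $T_i$, and the unbounded open set $\{|y_1\circ\Phi_{i-1}|>i+1\}$. Call the resulting map $\Psi_i$, and set $\Phi_i=\Phi_{i-1}\circ\Psi_i$. If $\Psi_i$ is close enough to the identity on $K_i$, then
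\[
	|\Phi_i-\Phi_{i-1}|<2^{-i}\epsilon\ \text{ on $K_i$},\qquad |y_1\circ\Phi_i|>i+1\ \text{ on $T_i$}.
\]
The sequence $\Phi_i$ converges locally uniformly on $\B$. For small $\epsilon$ the limit $\Phi$ has maximal rank at $0$, so it is a contact embedding of $\B$. Since $T_i\subset K_k$ for all $k>i$, we have
\begin{equation}\label{eq:large}
	|y_1\circ\Phi|>i\quad\text{on $T_i$ for every $i\in\N$}.
\end{equation}

The projection $\pi(x,y,z)=(y,z)$ has Legendrian fibres. Hence $\pi\circ\Phi\colon\B\to\C^{n+1}$ is a holomorphic submersion whose nonempty fibres are closed, $n$-dimensional, Legendrian submanifolds of $\B$. The function $y_1\circ\Phi$ is constant on each fibre, so by \eqref{eq:large} each fibre meets only finitely many of the sets $T_i$. A divergent path in a fibre is divergent in $\B$, and by (L3) it has infinite length. Thus all fibres are complete.
\end{proof}

\end{document}
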